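\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The critical exponent for continuous projections\\ of Frostman measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Almost every projection of an $s$-Frostman measure onto an $m$-plane has a continuous density when $s>2m$, whatever the ambient dimension. We prove that this classical threshold is sharp only for $m=1$, and that the critical exponent lies between $m+\sqrt m-\frac12$ and $m+\sqrt m+o(1)$. Along perfect squares it equals $m+\sqrt m+o(1)$. The upper bound comes from a tail estimate for non-sparse slices. The lower bound comes from a lacunary measure all of whose projections are unbounded. The same exponent governs the continuity of Gaussian local times in the absence of local nondeterminism.
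\end{abstract}

\section{Introduction}

The regularity of projected measures has been studied since the projection theorem of Marstrand \cite{Marstrand} and its potential-theoretic proofs by Kaufman and Mattila, see \cite{MattilaBook}. These works settle the question of absolute continuity. Much less is known about the boundedness and the continuity of the densities. To state the problem, we denote by $\Gr(n,m)$ the set of $m$-dimensional subspaces of $\R^n$, with its invariant probability measure, and by $\pi_V\mu$ the image of a measure $\mu$ under the orthogonal projection onto $V$.

\begin{definition}
A nonzero compactly supported Borel measure $\mu$ on $\R^n$ is \emph{$s$-Frostman} if $\mu(B(x,r))\le Cr^s$ for some $C$ and all $x,r$. The \emph{critical exponent} $s(m)$ is the infimum of the $s$ with the following property: for every $n>m$ and every $s$-Frostman measure $\mu$ on $\R^n$, the measure $\pi_V\mu$ has a continuous density for almost every $V\in\Gr(n,m)$.
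\end{definition}

If $s>m$, almost every projection has a density in $L^2$. Falconer's Fourier method \cite{Falconer} gives a continuous density when $s>2m$. This is how Falconer and O'Neil \cite{FO} and Peres and Schlag \cite{PS} obtained interior points in projections of sets, see \cite{MattilaSurvey}. Thus $m\le s(m)\le 2m$, which leaves two questions:
\[
\mathcal Q_1:\qquad\text{\emph{For which $m$ is the threshold $2m$ sharp?}}
\]
\[
\mathcal Q_2:\qquad\text{\emph{When it is not sharp, what replaces it?}}
\]
Two classical examples speak in favour of $2m$. First, Besicovitch sets show that $s(1)=2$, see \cite{MattilaSurvey}. Second, if $n\ge2m$, the measure $|x|^{m-n}dx$ on the unit ball has finite $s$-energy for every $s<2m$, and all its projections are unbounded. Hence no argument based on energies alone can lower the threshold.

These questions belong to the case $p=\infty$ of a problem of D\k{a}browski, Orponen and Villa \cite[Question~1]{DOV}. They ask for which $1\le p,q\le\infty$ an $s$-Frostman measure satisfies
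\[
\mathfrak I(p,q):=\Big(\int_{\Gr(n,m)}\|\pi_V\mu\|_{p}^q\,dV\Big)^{1/q}<\infty .
\]
They prove this for $p=q<2+(s-m)/(n-s)$, and for $p=\infty$ they record the range $s>2m$, $q=2$. Further mixed norm estimates are due to Liu \cite{Liu}. For lines in the plane, sharp results were obtained by Orponen \cite{Orponen}, Vergara \cite{Vergara} and Yi \cite{Yi}. The work closest to ours is that of Hong, Liang and Shen \cite{HLS}, who insert Kakeya maximal estimates into the argument of Peres and Schlag. They go below $2m$ for the interior problem in certain ranges of $(n,m)$, such as $(4,2)$. We know of no earlier bound for densities which is below $2m$ in all ambient dimensions, and of no earlier counterexample above $m+1$.

Our approach comes from another subject. Esser, Jaffard and Vedel \cite{EJV} recently constructed Gaussian wavelet series whose H\"older exponent changes on a large random set, although it changes at no fixed point. They use very lacunary scales, and at each scale they place enough isolated coefficients for some of the Gaussian multipliers to be abnormally small. Following these multipliers along a tree produces the exceptional points. They also show that the effect disappears for non-sparse series. We apply this mechanism to projections. An isolated coefficient is replaced by a small flat plate, and its multiplier by the least singular value of the projection restricted to the plate. When this value is small, the plate collapses and its mass concentrates. We then prove that no Frostman measure can do appreciably better.

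\begin{theorem}\label{thm:main}
For every $m\ge2$ one has $m+1<s(m)<2m$. Moreover, there is an absolute constant $C$ such that
\[
m+\sqrt m-\frac12\ \le\ s(m)\ \le\ m+\sqrt m+C\,\frac{\log^2m}{\sqrt m},
\]
and $s(m)\ge m+\sqrt m$ whenever $m$ is a perfect square.
\end{theorem}

This answers $\mathcal Q_1$ completely. It answers $\mathcal Q_2$ up to an additive error $\frac12+o(1)$, and up to $o(1)$ along the squares. We do not obtain the exact value of $s(m)$ for a given $m\ge2$, and the last upper bound is informative only for large $m$.

The same bounds hold with ``bounded'' in place of ``continuous'', because the counterexamples fail in a strong sense. As in \cite{EJV}, the failure cannot be seen from a fixed point. Let $\underline{\dim}(\nu,y)=\liminf_{r\to0}\log\nu(B(y,r))/\log r$. If $s>m$, a first moment estimate shows that
\[
\text{for every }x,\ \text{for almost every }V,\qquad \underline{\dim}(\pi_V\mu,\pi_Vx)\ge m .
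\]
For our measures, \emph{every} $V$ admits a dense set of points $x\in\operatorname{spt}\mu$ at which this inequality is false.

We also obtain a nearly optimal range of $q$ for which $\mathfrak I(\infty,q)$ is finite (Corollary~\ref{cor:mixed}), and we identify $s(m)$ as the critical exponent for the continuity of local times of Gaussian fields in $\R^m$ (Corollary~\ref{cor:local}).

Section~\ref{sec:recall} fixes the notation and states the known results that we use. Section~\ref{sec:general} contains general estimates on random projections, including the bound $s(m)<2m$. Section~\ref{sec:nonsparse} studies non-sparse slices and proves the asymptotic upper bound. Section~\ref{sec:lacunary} gives the lacunary construction and the application to local times.

\section{Frostman measures and projections}\label{sec:recall}

Constants in $\lesssim$ may depend on the dimensions, the exponents and the fixed kernels, but not on the scales. We write $|\mu|$ for the total mass of a measure, $|E|$ for the Lebesgue measure of a set, and $\ell(Q)$ for the side of a cube. An $s$-Frostman measure is \emph{normalized} if it is carried by $Q_0=[0,1)^n$ and its Frostman constant is $1$. It suffices to consider such measures. They satisfy $|\mu|\lesssim1$ and $s\le n$.

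Let $\pi_d:\R^n\to\R^d$ consist of the first $d$ rows of a uniformly distributed orthogonal matrix. For $v\ne0$, one has \cite[Lemma~3.11]{MattilaBook}
\begin{equation}\label{eq:smallball}
\PP(|\pi_dv|\le t)\lesssim (t/|v|)^d .
\end{equation}
Let $G_d$ be a $d\times n$ matrix with independent standard Gaussian entries, $d\le n$. By rotation invariance,
\begin{equation}\label{eq:polar}
G_d=A\pi_d\quad\text{in law, where $A=(G_dG_d^T)^{1/2}$ is invertible and independent of }\pi_d .
\end{equation}
The \emph{marginal} of a function $f$ on a subspace $V$ is $f_V(y)=\int_{V^\perp}f(y+z)\,dz$.

For a kernel $\kappa$ on $\R^d$, put $\kappa_\delta=\delta^{-d}\kappa(\cdot/\delta)$. Fix a real smooth radial function $\chi$ supported in $B(0,1/2)\subset\R^n$, with $\widehat\chi(\xi)=1+O(|\xi|^n)$. In lower dimensions, $\chi$ denotes its marginal. Put
\[
\varphi=\chi*\chi,\qquad \psi=\varphi_{1/2}-\varphi=\psi'*\omega,\qquad\text{where }\ \psi'=\chi_{1/2}-\chi,\quad\omega=\chi_{1/2}+\chi .
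\]
The operators $S_j\nu=\nu*\varphi_{2^{-j}}$ and $\Delta_j\nu=\nu*\psi_{2^{-j}}$ commute with orthogonal projections. If $\sum_{j\ge0}\|\Delta_j\nu\|_\infty<\infty$, then $\nu$ has a continuous density.

Finally, let $f^*_\delta(e)$ be the largest average of $|f|$ over a tube of length $1$, radius $\delta$ and direction $e$. Wolff's theorem \cite{Wolff}, interpolated with the trivial $L^1$ and $L^\infty$ bounds, states that for $d\ge3$, $1\le p<\infty$ and $\ep>0$,
\begin{equation}\label{eq:wolff}
\int_{S^{d-1}}(f_\delta^*)^p\lesssim\delta^{-d+\min\{p,(d+2)/2\}-\ep}\int_{\R^d}|f|^p .
\end{equation}
It is used only in Proposition~\ref{prop:2m}.

\section{Random projections}\label{sec:general}

\subsection{Integrability}

We need a range of integrability which does not shrink as $n$ grows. We obtain it by successive conditioning, as in the moment method for Gaussian local times \cite{Pitt,GH}.

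\begin{lemma}\label{lem:moments}
Let $\mu$ be a normalized $s$-Frostman measure with $s\notin\mathbb Z$. Let $p\ge2$ be an integer and let $\kappa^1,\dots,\kappa^p$ be bounded compactly supported kernels on $\R^d$. For $\delta\le1$, put
\[
\Phi=\E\int\prod_{i=1}^p(G_d\mu*\kappa^i_\delta)(y)\,dy .
\]
\begin{enumerate}
\item[(i)] One has $|\Phi|\lesssim|\mu|\prod_{i=0}^{p-2}\delta^{-(d+i-s)_+}$.
\item[(ii)] If $\int\kappa^p=0$ and $0<s-d+2-p<1$, then $|\Phi|\lesssim|\mu|\,\delta^{s-d+2-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a translation of $y$,
\[
\Phi=\iint\kappa^1_\delta(y)\,\E\prod_{i=2}^p\kappa_\delta^i\big(y-G_d(x_i-x_1)\big)\,dy\,d\mu^{\otimes p}(x).
\]
Let $h_i$ be the distance from $x_i$ to the affine hull of $x_1,\dots,x_{i-1}$. Given the vectors $G_d(x_l-x_1)$ for $l<i$, the vector $G_d(x_i-x_1)$ is Gaussian with covariance $h_i^2\,\mathrm{Id}$. The modulus of the $i$-th factor therefore has conditional expectation $\lesssim(h_i+\delta)^{-d}$.

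For $t\le1$, the set $\{x_i\in Q_0:h_i\le t\}$ is covered by $\lesssim t^{-(i-2)}$ balls of radius $t$, so its measure is $\lesssim t^{s-i+2}$. Summing over dyadic $t\in[\delta,1]$ gives
\[
\int(h_i+\delta)^{-d}\,d\mu(x_i)\lesssim\delta^{-(d+i-2-s)_+}.
\]
Integration in $x_p,\dots,x_1$, in this order, proves (i).

The Gaussian density with covariance $h^2\,\mathrm{Id}$ has Lipschitz constant $\lesssim h^{-d-1}$. If $\int\kappa^p=0$, the conditional expectation of the last factor thus has modulus $\lesssim\delta(h_p+\delta)^{-d-1}$. Under the hypothesis of (ii), its integral in $x_p$ is $\lesssim\delta^{s-d+2-p}$, and the integrals in $x_{p-1},\dots,x_2$ are bounded.
\end{proof}

\begin{proposition}\label{prop:Lr}
Let $\mu$ be a normalized $s$-Frostman measure and let $d<s$. For $1\le r<s-d+2$,
\[
\E\|\pi_d\mu\|_r^r\lesssim|\mu| .
\]
\end{proposition}

\begin{proof}
Decreasing $s$ slightly, we may assume that $s\notin\mathbb Z$. Let $p=\lfloor s-d+2\rfloor\ge2$. We claim that
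\[
\E\|\Delta_jG_d\mu\|_r^r\lesssim|\mu|\,2^{-j(s-d+2-r)},\qquad p\le r\le p+1 .
\]
For $r=p$, use Lemma~\ref{lem:moments}(ii) with $\kappa^{p-1}=\kappa^p=\psi$ and the other kernels equal to $|\psi|$. For $r=p+1$, use Lemma~\ref{lem:moments}(i) with $p+1$ kernels equal to $|\psi|$. H\"older's inequality gives the intermediate values.

Since also $\|S_0G_d\mu\|_r^r\lesssim|\mu|$, summing the norms gives $\E\|G_d\mu\|_r^r\lesssim|\mu|$ for $p\le r<s-d+2$. Smaller $r$ follow by interpolation with $r=1$. Finally, \eqref{eq:polar} gives $\E\|G_d\mu\|_r^r=\E|\det A|^{1-r}\,\E\|\pi_d\mu\|_r^r$.
\end{proof}

\subsection{A first upper bound}

\begin{proposition}\label{prop:2m}
For every $m\ge2$, one has $s(m)\le2m-\frac1{30}$.
\end{proposition}

\begin{proof}
Let $\ep=1/30$ and $s=2m-\ep$, so that $n\ge m+2$. In this proof $\delta=2^{-j}$, and the constants in almost sure bounds may be random. We lower the dimension in two steps, using that $G_d$ has the law of the projection of $G_{d+1}$ onto an independent uniform hyperplane.

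Let $\nu=G_{m+2}\mu$ and $F(y)=\delta^{-m-2}\nu(B(y,3\delta))$. Lemma~\ref{lem:moments}(i) gives $\E\int F^{m+1}\lesssim\delta^{-1-2\ep}$. By the Borel--Cantelli lemma, almost surely $\int F^{m+1}\lesssim\delta^{-1-3\ep}$ for all $j$. Since $m+1\ge(m+4)/2$, estimate \eqref{eq:wolff} and a second use of that lemma show that, for almost every $e$,
\[
F^*_\delta(e)^{m+1}\lesssim\delta^{-m/2-1-5\ep},\qquad\text{hence}\qquad F_\delta^*(e)\lesssim\delta^{-3/4}.
\]
Let $y\in e^\perp$. Along each line of direction $e$ which meets $B(y,\delta)$, the integral of $F$ is at least $\delta^{-m-1}\pi_{e^\perp}\nu(B(y,\delta))$. It follows that $\nu'=G_{m+1}\mu$ almost surely satisfies
\[
\sup_y\nu'(B(y,\delta))\lesssim\delta^{m+1/4}.
\]

Now put $h=\nu'*\psi'_\delta$. The last bound gives $\|h\|_\infty\lesssim\delta^{-3/4}$. Moreover,
\[
\E|\widehat{\nu'}(\xi)|^2=\iint e^{-|\xi|^2|x-x'|^2/2}\,d\mu(x)\,d\mu(x')\lesssim|\xi|^{-s},
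\]
and $\widehat{\psi'}$ vanishes to order $n$ at the origin. Hence $\E\|h\|_2^2\lesssim\delta^{s-m-1}$, and almost surely $\|h\|_2^2\lesssim\delta^{m-1-2\ep}$. We apply \eqref{eq:wolff} in $\R^{m+1}$ with $p=5/2$:
\[
\int_{S^m}(h_\delta^*)^{5/2}\lesssim\delta^{-m+3/2-\ep}\,\delta^{-3/8}\,\delta^{m-1-2\ep}=\delta^{1/40}.
\]
Since $\Delta_j\nu'=h*\omega_\delta$, one has $\|\Delta_j\pi_{e^\perp}\nu'\|_\infty\lesssim h^*_\delta(e)$. These norms are thus summable for almost every $e$. Therefore $G_m\mu$ almost surely has a continuous density, and so does $\pi_m\mu$ by \eqref{eq:polar}.
\end{proof}

\subsection{Marginals of bounded functions}

In this subsection $D=m+k$, the plane $V$ is uniform in $\Gr(D,m)$, and $R\ge1$ is fixed. We estimate the probability that a small set has a large section parallel to $V^\perp$. For a slab of thickness $t$, this probability is of order $t^k$. We show that slabs are almost extremal when $k$ is large compared with $\log m$.

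The proof iterates Drury's X-ray inequality \cite{Drury}, which squares the measure at each step. Recursions of this kind appear in the $k$-plane estimates of Bourgain \cite{Bourgain} and Oberlin \cite{Oberlin}, and in the analysis of linear hashing \cite{ADMPT}. To reach the power $k$, we combine the recursion with the monotonicity of conditional entropies which underlies Han's inequality \cite{Han}.

\begin{lemma}\label{lem:entropy}
There is $N=N(m,k)$ with the following property. Let $h$ be an $L$-Lipschitz function supported in $B(0,R)\subset\R^D$, with $|h|\le1\le L$. For $0<\lambda\le1$,
\[
\PP(\|h_V\|_\infty\ge\lambda)\lesssim\Big(\lambda^{-N}L^{m2^{-k}}\|h\|_2^2\Big)^k .
\]
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be independent vectors with the standard Gaussian law $\mathcal N$ on $\R^D$. Put $H_i=\{v_1,\dots,v_i\}^\perp$ and $V=H_k$. Define $F_i:H_i\to[0,1]$ and $a_i$ by
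\[
F_0=h^2,\qquad F_i=\Big(\frac{(F_{i-1})_{H_i}}{2R}\Big)^{D+1},\qquad a_i=\int_{H_i}F_i .
\]
Each $F_i$ is supported in $B(0,R)$, and $a_0\ge a_1\ge\dots\ge a_k$.

Let $d=\dim H_{i-1}$. Every $g:[-R,R]\to[0,1]$ satisfies
\[
\Big(\int g\Big)^{D+1}\lesssim\Big(\int g\Big)^{d+1}\lesssim\iint g(t)g(t')|t-t'|^{d-1}\,dt\,dt',
\]
because at least half of the mass of $g$ lies at distance at least $\frac14\int g$ from any given $t$. We apply this to $F_{i-1}$ on each line orthogonal to $H_i$, integrate over these lines, and average over their direction. Polar coordinates give
\begin{equation}\label{eq:square}
\E[a_i\mid v_1,\dots,v_{i-1}]\le Ca_{i-1}^2,\qquad C\ge1 .
\end{equation}

Let $\Omega=\{\|h_V\|_\infty\ge\lambda\}$, and assume that $\PP(\Omega)>0$. By Jensen's inequality, $F_k\gtrsim|h_V|^{2(D+1)^k}$. On $\Omega$, one has $|h_V|\ge\lambda/2$ on a ball of radius $\gtrsim\lambda/L$. With $N=2(D+1)^k+m$, we obtain
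\begin{equation}\label{eq:ak}
a_k\gtrsim\lambda^NL^{-m}\qquad\text{on }\Omega .
\end{equation}

Let $\QQ=\PP(\cdot\mid\Omega)$, and denote relative entropy by $\mathrm{KL}$. Put
\[
b_i=\E_\QQ\,\mathrm{KL}\big(\QQ(v_i\in\cdot\mid v_1,\dots,v_{i-1})\,\big\|\,\mathcal N\big).
\]
The chain rule gives $\sum_ib_i=-\log\PP(\Omega)$. The $v_i$ are exchangeable under $\QQ$, since $\Omega$ depends only on their span. By convexity, removing $v_1$ from the conditioning does not increase $b_i$, and by exchangeability it yields $b_{i-1}$. Hence $0\le b_1\le\dots\le b_k$.

Recall that $\E_{P'}\log Z\le\mathrm{KL}(P'\|P)$ whenever $Z\ge0$ and $\E_PZ\le1$. The variables $\log a_i$ are bounded on $\Omega$, so \eqref{eq:square} implies
\[
\E_\QQ\log a_i-2\,\E_\QQ\log a_{i-1}\le b_i+\log C .
\]
We multiply by $2^{-i}$ and sum. As $2^{-i}$ decreases and $b_i$ does not, Chebyshev's sum inequality gives
\[
2^{-k}\E_\QQ\log a_k-\log a_0\le\sum_{i=1}^k2^{-i}b_i+\log C\le-\frac1k\log\PP(\Omega)+\log C .
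\]
The lemma now follows from \eqref{eq:ak}.
\end{proof}

\begin{proposition}\label{prop:kplane}
Assume that $2^k\ge8m$, and put $\theta=2k^2m2^{-k}$.
\begin{enumerate}
\item[(i)] If $f$ is bounded with compact support in $\R^D$, then $f_V$ almost surely has a continuous version.
\item[(ii)] Fix $a\in(0,1)$. Every Borel set $E\subset B(0,R)$ satisfies
\[
\PP(\|(1_E)_V\|_\infty\ge a)\lesssim|E|^{k-\theta}.
\]
\end{enumerate}
\end{proposition}

Assertion (i) also follows from \cite{Bourgain,Oberlin}. What matters below is the exponent in (ii).

\begin{proof}
Let $|f|\le1$ be supported in $B(0,R)$, and let $H$ be a uniform hyperplane. By Plancherel's theorem and polar coordinates,
\[
\E\|(\Delta_jf)_H\|_2^2=C\int|\widehat{\Delta_jf}(\xi)|^2\,|\xi|^{-1}\,d\xi\lesssim2^{-j}.
\]
The function $(\Delta_jf)_H$ is uniformly bounded and has Lipschitz constant $\lesssim2^j$. Choose $V$ uniformly in $H$ and apply Lemma~\ref{lem:entropy} in $H$, with $k-1$ in place of $k$. The outer power may be dropped, since a probability is at most $1$. With $\eta=1/(4N)$, averaging over $H$ gives
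\begin{equation}\label{eq:LP}
\PP\big(\|(\Delta_jf)_V\|_\infty\ge2^{-\eta j}\big)\lesssim2^{j/4}\,2^{jm2^{1-k}}\,2^{-j}\le2^{-j/2}.
\end{equation}
The Borel--Cantelli lemma proves (i).

For (ii), we may assume that $|E|$ is small and positive. Let $f=1_E$, and let $J$ be the least integer such that $2^{-J}\le|E|^{2k}$. By \eqref{eq:LP}, outside an event of probability $\lesssim|E|^k$,
\[
\|f_V-(S_Jf)_V\|_\infty\le\sum_{j\ge J}2^{-\eta j}\le a/2 .
\]
On the other hand, Lemma~\ref{lem:entropy} applied to a constant multiple of $S_Jf$ gives
\[
\PP\big(\|(S_Jf)_V\|_\infty\ge a/2\big)\lesssim\big(2^{Jm2^{-k}}|E|\big)^k\lesssim|E|^{k-\theta}.\qedhere
\]
\end{proof}

\section{Regularity of non-sparse slices}\label{sec:nonsparse}

In this section $m$ is larger than a suitable absolute constant, and $\mu$ is a normalized $s$-Frostman measure. We put
\[
k=\lceil3\log_2m\rceil,\qquad D=m+k,\qquad u=s-m,\qquad p=u+1-\frac1m,
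\]
and we assume that $u>k+1$. Proposition~\ref{prop:kplane} then holds with $\theta\le1/(2m)$. We write $\pi_D=(\pi_m,\pi')$. Given $\pi_m$, the rows of $\pi'$ form a uniform orthonormal $k$-frame of $\ker\pi_m$. We denote conditional probability and expectation given $\pi_m$ by $\PP'$ and $\E'$.

The density of $\pi_m\mu$ is large when some fibre of $\pi_m$ carries a large mass. Suppose that this mass is spread out along the fibre. The $k$ auxiliary coordinates then show that the density of $\pi_D\mu$ is large on a fixed portion of a $k$-plane, which is unlikely by Proposition~\ref{prop:kplane}. We first make this precise, and then reduce arbitrary fibres to this case.

\subsection{The mass of a spread slice}

\begin{definition}
Let $I\subset\R^m$ be a dyadic cube of side $\delta\le1$. The \emph{slice} $\mu_I$ is the restriction of $\delta^{-m}\mu$ to $\pi_m^{-1}(I)$. A \emph{piece} of $\mu_I$ is its restriction to a union of dyadic cubes of side $\delta$. Let $Q\subset Q_0$ be dyadic with $\ell(Q)\ge\delta$. A piece $\nu$ is \emph{spread in $Q$} if it is carried by $Q$ and
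\[
\nu(Q')\le\Big(\frac{\ell(Q')}{\ell(Q)}\Big)^{k+1}|\nu|\qquad\text{for all dyadic }Q'\subset Q\text{ with }\ell(Q')\ge\delta .
\]
We denote by $\Lambda(Q,I)$ the largest mass of such a piece, and we put $\Lambda(Q)=\sup_{\ell(I)\le\ell(Q)}\Lambda(Q,I)$.
\end{definition}

These quantities are measurable functions of $\pi_m$, since only countably many pieces are involved.

\begin{lemma}\label{lem:energy}
Fix $\pi_m$ and a dyadic $\delta\le1$. Let $\nu$ be a measure on $Q_0$ whose image under $\pi_m$ is carried by a cube of side $\delta$. Assume that $\nu(Q)\le T\ell(Q)^{k+1}$ for all dyadic $Q$ with $\ell(Q)\ge\delta$. For $z\in\R^k$, let $J(z)$ be the dyadic cube of side $\delta$ containing $z$, and put
\[
h_\nu(z)=\delta^{-k}\,\pi'\nu(J(z)).
\]
Then $\int h_\nu=|\nu|$ and $\E'\int h_\nu^2\lesssim T^2$.
\end{lemma}

\begin{proof}
The first assertion is clear. For $\nu\otimes\nu$-almost every pair with $|x-x'|\ge2\sqrt m\,\delta$, the component of $x-x'$ in $\ker\pi_m$ has length at least $|x-x'|/2$. Thus \eqref{eq:smallball} gives
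\[
\E'\int h_\nu^2\le\delta^{-k}\iint\PP'\big(|\pi'(x-x')|\le\sqrt k\,\delta\big)\,d\nu\,d\nu\lesssim\iint\frac{d\nu(x)\,d\nu(x')}{(|x-x'|+\delta)^k}\lesssim T|\nu|\le T^2.\qedhere
\]
\end{proof}

Let $Q$ be a dyadic cube with side $\rho$ and lower corner $x_Q$; cubes of measure zero are ignored. Let $\mu^Q$ be the image of $\rho^{-s}\mu|_Q$ under $x\mapsto(x-x_Q)/\rho$. This measure is normalized, and
\begin{equation}\label{eq:count}
\sum_{\ell(Q)=\rho}|\mu^Q|\lesssim\rho^{-s}.
\end{equation}
Let $f^Q$ be the density of $\pi_D\mu^Q$, and let $\mathcal M$ be the centred Hardy--Littlewood maximal operator. For $K\ge1$, put
\[
E_Q(K)=\{w\in\R^D:\ |w|\le4\sqrt n,\ \mathcal Mf^Q(w)>aK\}.
\]
We say that $E\subset\R^D$ is \emph{crossed} if $\|(1_E)_{\R^m}\|_\infty\ge a$. The constant $a=a(n,m)>0$ is fixed by the next lemma.

\begin{lemma}\label{lem:crossed}
If $a$ is small enough, the following holds. Whenever $\Lambda(Q,I)\ge K\ell(Q)^u$ for some $I$, one has $\PP'(E_Q(K)\text{ is crossed})\ge3/4$.
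\end{lemma}

\begin{proof}
Let $\rho=\ell(Q)$ and $\delta=\ell(I)/\rho$. Take a spread piece of mass $\Lambda(Q,I)$, rescale $Q$ onto $Q_0$, and multiply by $\rho^{-u}$. We obtain a measure $\nu$ of mass $M\ge K$ such that
\[
\nu\le\delta^{-m}\mu^Q|_{\pi_m^{-1}(\tilde I)},
\]
where $\tilde I$ is a cube of side $\delta$. Lemma~\ref{lem:energy} applies with $T=M$. Hence $\int h_\nu^2\le CM^2$ with conditional probability at least $3/4$.

The function $h_\nu$ vanishes outside $B=B(0,2\sqrt n)\subset\R^k$. The set $Z=\{h_\nu>M/(2|B|)\}$ thus satisfies $\int_Zh_\nu\ge M/2$. On the above event, the Cauchy--Schwarz inequality gives $|Z|\ge1/(4C)$. If $(y,z)\in\tilde I\times Z$, the average of $f^Q$ over the cube $\tilde I\times J(z)$ is at least $h_\nu(z)\gtrsim K$. Therefore $\tilde I\times Z\subset E_Q(K)$ and $|Z|\ge a$, provided that $a$ is small.
\end{proof}

The weak type inequalities for $\mathcal M$ and Proposition~\ref{prop:Lr} give
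\begin{equation}\label{eq:size}
|E_Q(K)|\lesssim K^{-1},\qquad\E|E_Q(K)|\lesssim K^{-r}|\mu^Q|\quad\text{for }1\le r<u-k+2 .
\end{equation}

\begin{remark}\label{rem:rotation}
Let $U$ be an independent uniform orthogonal map of $\R^D$. Then $U\pi_D$ has the same law as $\pi_D$, and this substitution replaces each $E_Q(K)$ by $UE_Q(K)$. We may therefore compute probabilities by freezing $\pi_D$ and replacing the coordinate plane $\R^m$ by a uniform $V\in\Gr(D,m)$.
\end{remark}

\begin{proposition}\label{prop:tail}
For every dyadic $Q\subset Q_0$ and every $K\ge1$,
\[
\PP\big(\Lambda(Q)>K\ell(Q)^u\big)\lesssim K^{-p}|\mu^Q| .
\]
In particular, almost surely, all the $\Lambda(Q)$ are finite.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:crossed}, Remark~\ref{rem:rotation} and Proposition~\ref{prop:kplane}(ii), the probability is $\lesssim\E|E_Q(K)|^{k-\theta}$. By \eqref{eq:size}, this is $\lesssim K^{-(k-1-\theta)-r}|\mu^Q|$. Take $r=u-k+2-1/(2m)$.
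\end{proof}

This already gives mixed norm estimates.

\begin{corollary}\label{cor:mixed}
Let $m$ be large and $s>m+\sqrt m+3\log_2m+3$. Every $s$-Frostman measure satisfies $\mathfrak I(\infty,q)<\infty$ for $q<s-m+1-\frac1m$. If $s<n$ is an integer, this fails for some $s$-Frostman measure when $q=s-m+1$.
\end{corollary}

\begin{proof}
If $\|\pi_m\mu\|_\infty>K\ge1$, some slice satisfies $|\mu_I|>K$. Let $Q\subset Q_0$ maximize $\mu_I(Q)/\ell(Q)^{k+1}$ among the dyadic cubes with $\ell(Q)\ge\ell(I)$. Then $\mu_I|_Q$ is spread in $Q$, so $\Lambda(Q)>K\ell(Q)^{k+1}$. Proposition~\ref{prop:tail} and \eqref{eq:count} give
\[
\PP(\|\pi_m\mu\|_\infty>K)\lesssim K^{-p}\sum_{j\ge0}2^{-j((u-k-1)p-s)}.
\]
The series converges, because $(u-k-1)p>(\sqrt m+1)u>s$.

For the last assertion, let $\mu$ be Lebesgue measure on an $s$-dimensional disc, and let $G'$ be the restriction of $G_m$ to the plane of the disc. Then $\|G_m\mu\|_\infty=C\det(G'G'^T)^{-1/2}$. This determinant is distributed as a product of independent $\chi^2$ variables with $s,s-1,\dots,s-m+1$ degrees of freedom. Hence $\E\|G_m\mu\|_\infty^q=\infty$ for $q=s-m+1$. The same formula with $n$ in place of $s$ gives $\E|\det A|^{-q}<\infty$, and we conclude by \eqref{eq:polar}.
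\end{proof}

\subsection{Two distant cubes in one slice}

The logarithmic term in Corollary~\ref{cor:mixed} arises because one slice could collect mass from many small cubes. To remove it, we show that these cubes must lie close together, in the spirit of Wolff's two-ends argument \cite{Wolff}. From now on, assume that $\sqrt m\le u\le2\sqrt m$, and put
\[
b=(2k+1)u,\qquad\beta=\frac{4b+7}m,\qquad\gamma=(k+2)\beta .
\]
There is an absolute constant $C_1$ such that $\gamma(u+1)\le C_1\log^2m$. In particular, $\beta<\gamma<1$ for large $m$.

\begin{lemma}\label{lem:two}
Almost surely, the following holds for every sufficiently small dyadic $\rho$. If $Q$ and $Q'$ have side $\rho$, and some $I$ satisfies $\min\{\Lambda(Q,I),\Lambda(Q',I)\}\ge\rho^{k+1}$, then $|x_Q-x_{Q'}|<\rho^{1-\beta}$.
\end{lemma}

\begin{proof}
It suffices to show that the conclusion fails at scale $\rho$ with probability $\lesssim\rho$. Write $E_Q=E_Q(\rho^{k+1-u})$.

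Fix $\pi_m$ for which the conclusion fails, choose corresponding $Q,Q',I$, and put $v=x_Q-x_{Q'}$. Both cubes meet $\pi_m^{-1}(I)$, so $|\pi_mv|\le C\rho$. By \eqref{eq:smallball}, applied in $\ker\pi_m$, there is a constant $a'>0$ such that $\PP'(|\pi_Dv|\ge a'|v|)\ge3/4$. Together with Lemma~\ref{lem:crossed}, this shows that, with conditional probability at least $1/4$,
\begin{equation}\label{eq:pair}
E_Q\text{ and }E_{Q'}\text{ are crossed},\qquad|\pi_mv|\le C\rho,\qquad|\pi_Dv|\ge a'\rho^{1-\beta}.
\end{equation}
We therefore only need to bound the probability that some pair satisfies \eqref{eq:pair}.

Let $\Sigma=\sum_{\ell(Q)=\rho}|E_Q|$. We use \eqref{eq:count} and \eqref{eq:size} with $r=u-k+1$. Since $u^2\ge m$, we obtain
\[
\E\Sigma\lesssim\rho^{(u-k)^2-1-m-u}\le\rho^{-b}.
\]
Thus $\Sigma\le\rho^{-b-1}$ outside an event of probability $\lesssim\rho$. Freeze $\pi_D$ with this property, and let $V$ be uniform as in Remark~\ref{rem:rotation}.

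Call $Q$ \emph{light} if $|E_Q|\le\rho^{b+2}$. Since $k-\theta\ge2$, Proposition~\ref{prop:kplane}(ii) shows that the probability that $E_Q$ is crossed for some light $Q$ is
\[
\lesssim\sum_{Q\text{ light}}|E_Q|^2\le\rho^{b+2}\Sigma\le\rho .
\]
At most $\rho^{-2b-3}$ cubes are not light. For each pair of them, the last two conditions in \eqref{eq:pair} hold with probability $\lesssim\rho^{\beta m}$, by \eqref{eq:smallball}. These pairs contribute $\lesssim\rho^{\beta m-4b-6}=\rho$ in total.
\end{proof}

\subsection{Continuity of the density}

We now take
\begin{equation}\label{eq:u}
u^2=m+C_1\log^2m+2,
\end{equation}
which is compatible with $u\le2\sqrt m$ for large $m$.

\begin{lemma}\label{lem:decomposition}
Almost surely, for every $\ep>0$ there is $T<\infty$, depending only on $\ep$ and $\pi_m$, with the following property. Every slice $\mu_I$ has a piece $\nu$ such that
\[
|\mu_I-\nu|\le\ep,\qquad\nu(Q)\le T\ell(Q)^{k+1}\quad\text{for all dyadic $Q$ with }\ell(Q)\ge\ell(I).
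\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:tail} and \eqref{eq:count}, the probability that $\Lambda(Q)>\rho^\gamma$ for some $Q$ of side $\rho$ is $\lesssim\rho^{(u-\gamma)p-s}$. By \eqref{eq:u},
\[
(u-\gamma)p-s\ge u^2-m-\gamma(u+1)-\frac um\ge1 .
\]
Hence, almost surely, there is a dyadic $\rho_0<1$ such that $\Lambda(Q)\le\ell(Q)^\gamma$ whenever $\ell(Q)\le\rho_0$, and such that Lemma~\ref{lem:two} applies to all $\rho\le\rho_0$. We may take $\rho_0$ as small as we wish. Put
\[
T=\max\Big\{1,\ \max_{\ell(Q)>\rho_0}\frac{\Lambda(Q)}{\ell(Q)^{k+1}}\Big\}<\infty .
\]

Start with $\nu=\mu_I$ and repeat the following step. Choose a dyadic cube $Q\subset Q_0$, of side $\rho\ge\ell(I)$, which maximizes $\tau=\nu(Q)/\rho^{k+1}$. Then $\nu|_Q$ is spread in $Q$, so $\nu(Q)\le\Lambda(Q,I)$. If $\tau<1$ or $\rho>\rho_0$, then $\tau\le T$ and we stop. Otherwise, we remove from $\nu$ all dyadic cubes $Q'$ of side $\rho$ with $|x_{Q'}-x_Q|<\rho^{1-\beta}$.

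The removed cubes are covered by boundedly many dyadic cubes of side comparable to $\rho^{1-\beta}$. By the maximality of $\tau$, the removed mass is
\[
\lesssim\tau\rho^{(1-\beta)(k+1)}=\nu(Q)\rho^{-\beta(k+1)}\le\rho^{\gamma-\beta(k+1)}=\rho^\beta .
\]
No scale $\rho$ is used for two removals. Indeed, the two chosen cubes would satisfy the hypothesis of Lemma~\ref{lem:two}, so the second one would already have been removed. The procedure therefore stops, and the total removed mass is $\lesssim\rho_0^\beta$. This is at most $\ep$ when $\rho_0$ is small.
\end{proof}

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that $s(m)\le m+\sqrt m+Cm^{-1/2}\log^2m$ for every $m\ge2$.
\end{theorem}

\begin{proof}
Since $s(m)\le2m$, we may assume that $m$ is large. It suffices to prove continuity when $u=s-m$ is given by \eqref{eq:u}.

Let $g$ and $f$ be the densities of $\pi_m\mu$ and $\pi_D\mu$, so that $g(y)=\int f(y,z)\,dz$ almost everywhere. Let $t$ be a positive integer. By Proposition~\ref{prop:kplane}(i) and Remark~\ref{rem:rotation}, the function $y\mapsto\int\min\{f(y,z),t\}\,dz$ almost surely has a continuous version, and this version is $\lesssim t$. Let $g_t$ be its conditional expectation given $\pi_m$. By dominated convergence, $g_t$ is continuous.

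Let $f_\delta$ be obtained by averaging $f$ over the dyadic cubes of side $\delta$. Then $f_\delta\to f$ almost everywhere. By the theorems of Fubini and Fatou, for almost every $\pi_m$ and almost every $y$,
\[
0\le g(y)-g_t(y)=\E'\int(f(y,z)-t)_+\,dz\le\liminf_{\delta\to0}\E'\int(f_\delta(y,z)-t)_+\,dz .
\]
Fix $\ep>0$. Let $I$ be the dyadic cube of side $\delta$ containing $y$, and let $T$ and $\nu$ be given by Lemma~\ref{lem:decomposition}. In the notation of Lemma~\ref{lem:energy}, one has $f_\delta(y,\cdot)=h_\nu+h_{\mu_I-\nu}$. Hence
\[
(f_\delta(y,\cdot)-t)_+\le h_{\mu_I-\nu}+h_\nu^2/t .
\]
Lemma~\ref{lem:energy} now gives $\|g-g_t\|_\infty\le\ep+CT^2/t$. Letting $t\to\infty$ and then $\ep\to0$, we see that $g$ is a limit in $L^\infty$ of continuous functions.
\end{proof}

\section{A Frostman measure with unbounded projections}\label{sec:lacunary}

We now adapt the lacunary selection of \cite[Section~5]{EJV}. Let $l\ge1$ be an integer. The restriction of $G_m$ to a plate of dimension $m+l$ has a singular value smaller than $\ep$ with probability of order $\ep^{l+1}$. About $\ep^{-(l+1)}$ plates are therefore needed for one of them to collapse. If they have equal masses and radius $r$, the collapsed plate has projected density about $\ep^lr^{-m}$. We choose the orientations from a net, so that a collapse occurs for every projection.

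Flat pieces with one common orientation were used to bound mixed norms in \cite{DOV}. In the plane, Vergara \cite{Vergara} distributes orientations among cells and generations.

\begin{theorem}\label{thm:lower}
Assume that $n\ge m+\max\{l+1,m/l\}$ and
\[
0<s<s_l:=m+\min\Big\{\frac ml,\ \frac{m(l+1)}{m+l}\Big\}.
\]
There are $\alpha>0$ and an $s$-Frostman probability measure $\mu$ on $\R^n$ such that, for every $V\in\Gr(n,m)$, the set
\[
\{x\in\operatorname{spt}\mu:\ \underline{\dim}(\pi_V\mu,\pi_Vx)\le m-\alpha\}
\]
is dense in $\operatorname{spt}\mu$. In particular, $\pi_V\mu$ has no bounded density on any open set which meets its support.
\end{theorem}

\subsection{One generation of plates}

Fix $s'\in(s,s_l)$. At $b=l/m$, the minimum below equals $s_l$. We can thus choose $b>l/m$ such that
\begin{equation}\label{eq:b}
s'\le\min\Big\{\frac{l+1}b,\ \frac{m+2l+1}{1+b}\Big\}.
\end{equation}
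Define $\alpha>0$ by $m-2\alpha=(m+l)/(1+b)$. The assumption on $n$ gives $s'<n$ and $(l+1)/n<b$.

\begin{lemma}\label{lem:block}
For arbitrarily small $\delta$, there is a $\delta$-separated finite set $P\subset B(0,1/2)$ whose uniform probability measure $\sigma$ has the following properties.
\begin{enumerate}
\item[(i)] $\sigma(B(x,t))\lesssim t^{s'}$ for all $x$ and all $t\ge\delta$.
\item[(ii)] For every $V\in\Gr(n,m)$, there is $y\in V$ such that $\pi_V\sigma(B(y,\delta))\gtrsim\delta^{m-2\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ep$ be small, $r=\ep^b$ and $\delta=\ep r$. We use the coordinate inclusions $\R^{l+2}\subset\R^{m+l+1}\subset\R^n$. Let $e_1,\dots,e_M$ be an $\ep$-net of the unit sphere of $\R^{l+2}$, with $M\asymp\ep^{-(l+1)}$. Choose $z_1,\dots,z_M\in B(0,1/4)$ at mutual distances $\gtrsim M^{-1/n}$. These distances are much larger than $r$.

The space $H_i=\R^{m+l+1}\cap e_i^\perp$ has dimension $m+l$. Let $\Gamma_i\subset H_i$ be a cubic lattice of mesh $\delta$. Define the plate $P_i=z_i+(\Gamma_i\cap B(0,r))$, and put $P=\bigcup_iP_i$. Each plate has mass $1/M$.

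If $\delta\le t\le r$, a ball of radius $t$ meets at most one plate, so its mass is $\lesssim\ep^{l+1}(t/r)^{m+l}$. By \eqref{eq:b}, this expression is at most $t^{s'}$ for $t=r$ and for $t=\delta$, hence for all intermediate $t$. If $r\le t\le1$, the ball meets $\lesssim1+Mt^n$ plates, so its mass is $\lesssim\ep^{l+1}+t^n\lesssim t^{s'}$. This proves (i).

Let $V\in\Gr(n,m)$. There is a unit vector $v\in V$ whose coordinates of indices $l+3,\dots,m+l+1$ vanish, since these are $m-1$ linear conditions. Its projection onto $\R^{m+l+1}$ has the form $\lambda e$, where $0\le\lambda\le1$ and $e$ is a unit vector of $\R^{l+2}$. Choose $i$ with $|e-e_i|\le\ep$. For $x\in H_i\cap B(0,r)$,
\[
|\langle x,v\rangle|=\lambda|\langle x,e-e_i\rangle|\le\delta .
\]
Thus $\pi_VP_i$ lies in a box with one side $2\delta$ and $m-1$ sides $2r$. This box is covered by $\lesssim\ep^{-(m-1)}$ balls of radius $\delta$. One of them has mass $\gtrsim\ep^{m+l}=\delta^{m-2\alpha}$.
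\end{proof}

\subsection{Selection among the collapsed plates}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use the sets $P^{(i)}$ and the measures $\sigma_i$ of Lemma~\ref{lem:block} along a sequence of scales $\delta_i\le1$. Put
\[
\rho_0=w_0=1,\qquad\rho_i=\frac{\rho_{i-1}\delta_i}4,\qquad w_i=\frac{w_{i-1}}{\#P^{(i)}} .
\]
Let $c$ be the implicit constant in Lemma~\ref{lem:block}(ii). By Lemma~\ref{lem:block}(i), $1/\#P^{(i)}\lesssim\delta_i^{s'}$. Once the previous scales are fixed, we can therefore take $\delta_i$ so small that
\begin{equation}\label{eq:lacunary}
w_i\le\rho_i^s\qquad\text{and}\qquad c\,w_{i-1}\delta_i^{m-2\alpha}\ge\rho_i^{m-\alpha}.
\end{equation}
This is where lacunarity is used: the gain from one collapse outweighs the cost of all earlier generations.

The cell of generation $0$ is the closed unit ball. The children of a cell $B(x,\rho_{i-1})$ are the closed balls $B(x+\rho_{i-1}z,\rho_i)$, for $z\in P^{(i)}$. They are contained in their parent, and distinct cells of generation $i$ are at distance at least $2\rho_i$. Let $\mu$ be the probability measure which gives mass $w_i$ to each cell of generation $i$.

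Let $\rho_i\le t<\rho_{i-1}$. A ball of radius $t$ meets at most one cell of generation $i-1$. The centres of the children which it meets lie in a ball of radius $4t$, and $4t/\rho_{i-1}\ge\delta_i$. Lemma~\ref{lem:block}(i) and \eqref{eq:lacunary} give
\[
\mu(B(x,t))\lesssim w_{i-1}(t/\rho_{i-1})^{s'}\le t^s .
\]
Hence $\mu$ is $s$-Frostman.

Now fix $V$. By Lemma~\ref{lem:block}(ii) and \eqref{eq:lacunary}, each cell of generation $i-1$ has a family of children, of total mass at least $\rho_i^{m-\alpha}$, whose projections lie in one ball of radius $5\rho_i$. Call these children \emph{$V$-good}. Start from any cell, and select a $V$-good child at each later generation. The selected cells shrink to a point $x\in\operatorname{spt}\mu$ such that
\[
\pi_V\mu\big(B(\pi_Vx,10\rho_i)\big)\ge\rho_i^{m-\alpha}\qquad\text{for all large }i .
\]
Thus $\underline{\dim}(\pi_V\mu,\pi_Vx)\le m-\alpha$. These points are dense, since the initial cell was arbitrary.
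\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Proposition~\ref{prop:2m} and Theorem~\ref{thm:upper}. Theorem~\ref{thm:lower} gives $s(m)\ge s_l$ for every $l$. For $m\ge2$, one has $s_1=m+2m/(m+1)\ge m+4/3$.

Let $l=\lfloor\sqrt m\rfloor$. Since $l^2\le m$, one has $s_l\ge m+l$. This covers the perfect squares, and more generally the case $\sqrt m\le l+\frac12$. Otherwise $\sqrt m<l+1<\sqrt m+\frac12$, and
\[
s_{l+1}=m+\frac m{l+1}\ge m+\sqrt m-\frac12 .\qedhere
\]
\end{proof}

\subsection{Local times of Gaussian fields}

Let $\lambda$ be a nonzero finite Borel measure on a compact metric space. Let $X_1,X_2,\dots$ be independent copies of a centred Gaussian field on this space, with continuous paths, and put $d(t,t')=\|X_1(t)-X_1(t')\|_{L^2}$. Assume that
\begin{equation}\label{eq:metric}
\lambda\{t':d(t,t')\le r\}\le Cr^s\qquad\text{for all }t\text{ and }r>0 .
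\end{equation}
For example, if $\lambda$ is Lebesgue measure on $[0,1]^N$ and $d(t,t')\gtrsim|t-t'|^H$, one can take $s=N/H$. The \emph{local time} of $X=(X_1,\dots,X_m)$ is the density of the image of $\lambda$ under $X$. Berman's Fourier method \cite{Berman} shows that it is continuous when $s>2m$. The classical results in the range $s>m$ assume local nondeterminism \cite{Pitt,GH}.

\begin{corollary}\label{cor:local}
If \eqref{eq:metric} holds with $s>s(m)$, then $X$ almost surely has a continuous local time on $\R^m$. For each $s<s(m)$, this conclusion fails for some field satisfying \eqref{eq:metric}.
\end{corollary}

\begin{proof}
Choose $\ep>0$ with $(1-\ep)s>s(m)$, and $n>m$ with $\ep n\ge2s+1$. Put $Y=(X_1,\dots,X_n)$. The set of pairs with $d(t,t')>\delta^{1-\ep}$ and $|Y(t)-Y(t')|\le2\delta$ has expected $\lambda\otimes\lambda$-measure $\lesssim\delta^{\ep n}$. Almost surely, its measure is thus at most $\delta^{2s}$ for all small dyadic $\delta$. For such $\delta$ and every $y$, the set $S=Y^{-1}(B(y,\delta))$ satisfies
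\[
\lambda(S)^2\le C\delta^{(1-\ep)s}\lambda(S)+\delta^{2s}.
\]
The image of $\lambda$ under $Y$ is therefore almost surely $(1-\ep)s$-Frostman. Since $X$ has the law of $\pi_mY$, with $\pi_m$ independent of $Y$, the first assertion follows.

For the second assertion, take an $s$-Frostman measure $\lambda$ whose projections fail to have a continuous density for a set of planes of positive measure. Put $X(x)=G_mx$ on its support, and use \eqref{eq:polar}.
\end{proof}

We close by collecting the explicit bounds.

\begin{theorem}
Let $m\ge2$. The continuity of projections of Frostman measures and the continuity of Gaussian local times under \eqref{eq:metric} have the same critical exponent $s(m)$. It satisfies
\[
\max_{l\ge1}\min\Big\{\frac ml,\frac{m(l+1)}{m+l}\Big\}\ \le\ s(m)-m\ \le\ \min\Big\{m-\frac1{30},\ \sqrt m+C\frac{\log^2m}{\sqrt m}\Big\}.
\]
In particular, $\limsup_{m\to\infty}\big(s(m)-m-\sqrt m\big)=0$.
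\end{theorem}

\begin{thebibliography}{99}

\bibitem{ADMPT} N. Alon, M. Dietzfelbinger, P. B. Miltersen, E. Petrank and G. Tardos. Linear hash functions. \emph{J. ACM}, 46:667--683, 1999.

\bibitem{Berman} S. M. Berman. Local times and sample function properties of stationary Gaussian processes. \emph{Trans. Amer. Math. Soc.}, 137:277--299, 1969.

\bibitem{Bourgain} J. Bourgain. Besicovitch type maximal operators and applications to Fourier analysis. \emph{Geom. Funct. Anal.}, 1:147--187, 1991.

\bibitem{DOV} D. D\k{a}browski, T. Orponen and M. Villa. Integrability of orthogonal projections, and applications to Furstenberg sets. \emph{Adv. Math.}, 407:108567, 2022.

\bibitem{Drury} S. W. Drury. $L^p$ estimates for the X-ray transform. \emph{Illinois J. Math.}, 27:125--129, 1983.

\bibitem{EJV} C. Esser, S. Jaffard and B. Vedel. Gaussian processes with random pointwise regularity. arXiv:2611.16465, 2026.

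\bibitem{Falconer} K. J. Falconer. Hausdorff dimension and the exceptional set of projections. \emph{Mathematika}, 29:109--115, 1982.

\bibitem{FO} K. J. Falconer and T. C. O'Neil. Convolutions and the geometry of multifractal measures. \emph{Math. Nachr.}, 204:61--82, 1999.

\bibitem{GH} D. Geman and J. Horowitz. Occupation densities. \emph{Ann. Probab.}, 8:1--67, 1980.

\bibitem{Han} T. S. Han. Nonnegative entropy measures of multivariate symmetric correlations. \emph{Information and Control}, 36:133--156, 1978.

\bibitem{HLS} G.-D. Hong, C.-W. Liang and C.-Y. Shen. On the Peres--Schlag orthogonal projection problem and Kakeya-type sets. arXiv:2607.00366, 2026.

\bibitem{Liu} B. Liu. Mixed-norm of orthogonal projections and analytic interpolation on dimensions of measures. \emph{Rev. Mat. Iberoam.}, 40:827--858, 2024.

\bibitem{Marstrand} J. M. Marstrand. Some fundamental geometrical properties of plane sets of fractional dimensions. \emph{Proc. London Math. Soc. (3)}, 4:257--302, 1954.

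\bibitem{MattilaBook} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{MattilaSurvey} P. Mattila. Hausdorff dimension, projections, intersections, and Besicovitch sets. arXiv:1712.09199, 2017.

\bibitem{Oberlin} R. Oberlin. Bounds for Kakeya-type maximal operators associated with $k$-planes. \emph{Math. Res. Lett.}, 14:87--97, 2007.

\bibitem{Orponen} T. Orponen. A note on higher integrability of projections. \emph{Bull. London Math. Soc.}, 57:3699--3708, 2025.

\bibitem{PS} Y. Peres and W. Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.}, 102:193--251, 2000.

\bibitem{Pitt} L. D. Pitt. Local times for Gaussian vector fields. \emph{Indiana Univ. Math. J.}, 27:309--330, 1978.

\bibitem{Vergara} V. Vergara. Failure of endpoint integrability for orthogonal projections of Frostman measures. arXiv:2611.39102, 2026.

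\bibitem{Wolff} T. Wolff. An improved bound for Kakeya type maximal functions. \emph{Rev. Mat. Iberoam.}, 11:651--674, 1995.

\bibitem{Yi} G. Yi. Sharp finite mixed-norm ranges of orthogonal line projections in $\R^2$. arXiv:2612.02699, 2026.

\end{thebibliography}

\end{document}
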